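\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Def}[Thm]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\abs}[1]{\lvert#1\rvert}

\title{From convex balls to convex bicombings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{convex bicombing, injective hull, systolic group, graph with convex balls, Helly theorem}
\subjclass[2020]{Primary 20F67; Secondary 53C23 and 05C12}

\begin{document}

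\begin{abstract}
We prove that every locally finite graph with convex balls embeds isometrically and equivariantly, as a coarsely dense subset, into a proper polyhedral space with a unique convex geodesic bicombing. In particular, every systolic group acts geometrically on a finite-dimensional space with an equivariant consistent convex bicombing. This applies to all finitely presented \(C(6)\) small cancellation groups and to all Artin groups of large type. The space is a convex subset of the injective hull of the graph, cut out by inequalities in three variables. Its convexity is deduced from a new Helly-type theorem for balls.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Convex bicombings for systolic groups}

A \textit{bicombing} on a metric space \(Y\) assigns to each pair of points \(x\), \(y\in Y\) a constant speed geodesic \(\sigma_{xy}\colon[0,1]\to Y\) from \(x\) to \(y\). It is \textit{convex} if all the functions
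\[
t\mapsto d(\sigma_{xy}(t),\sigma_{x'y'}(t))
\]
are convex, and \textit{conical} if each of them lies below its chord over \([0,1]\). It is \textit{consistent} if its geodesics are closed under passing to subsegments, and \textit{reversible} if \(\sigma_{xy}(t)=\sigma_{yx}(1-t)\). A consistent convex bicombing is a weak but exact form of non-positive curvature. Much of the theory of \(\CAT(0)\) spaces extends to this setting (see \cite{Basso}, \cite{Danielski}, \cite{DL}, \cite{KR}).

It is therefore of interest to know which groups act geometrically, that is, properly and cocompactly by isometries, on such spaces. Besides \(\CAT(0)\) groups, this is known for hyperbolic groups, by work of Lang \cite{Lang} and Descombes and Lang \cite{DL}, and more generally for Helly groups \cite{Helly}. Further examples come from Haettel's link conditions for simplicial complexes with ordered or cyclically ordered simplices \cite{Haettel}.

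One of the principal classes of non-positively curved groups is missing from this list. A simplicial complex is \textit{systolic} if it is connected, simply connected and flag, and no vertex link contains an induced cycle of length four or five (see \cite{Chepoi}, \cite{JS}). A group is systolic if it acts geometrically on such a complex. Examples include finitely presented classical and graphical \(C(6)\) small cancellation groups (see \cite{Wise}, \cite{OPrytula}) and Artin groups of large type \cite{HO}. In dimensions above two, the standard piecewise Euclidean metric of a systolic complex need not be \(\CAT(0)\), and it has been asked whether systolic groups are \(\CAT(0)\) groups (see \cite[Section~3.9]{FHT}). The closest general result known to us is due to Osajda and Przytycki \cite{OP}. They construct geodesics in a systolic complex which satisfy a conical inequality up to an additive error.

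In this article we obtain exact convexity, and the only feature of systolic complexes that we use is the convexity of balls. Throughout, graphs are simple and connected, and a graph is identified with its vertex set, equipped with the path metric. A set of vertices is \textit{convex} if it contains every shortest path between any two of its elements. The \(1\)-skeleta of systolic and of weakly systolic complexes have convex balls. We refer to the article \cite{CCG} by Chalopin, Chepoi and Giocanti for this and for a systematic study of such graphs. Our main result is the following.

\begin{Thm}\label{thm:main}
Let \(X\) be a locally finite graph with convex balls. Then there is a proper metric space \(Y\), containing \(X\) isometrically, with the following properties.
\begin{enumerate}
\item Every point of \(Y\) is at distance at most \(4\) from \(X\), and the action of \(\Aut(X)\) extends to an isometric action on \(Y\).
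\item \(Y\) is a locally finite polyhedral complex whose cells are isometric to polytopes in finite-dimensional \(\ell_\infty\)-spaces, and \(\Aut(X)\) permutes the cells.
\item \(Y\) has exactly one convex bicombing. It is consistent, reversible and equivariant under all isometries of \(Y\).
\end{enumerate}
\end{Thm}

There is no restriction on the dimension of the clique complex of \(X\), and no group action is needed. For groups we obtain the exact analogue of \cite[Theorem~1.3]{DL}, which treats the hyperbolic case.

\begin{Cor}\label{cor:groups}
Let \(G\) act geometrically on a graph with convex balls. Then \(G\) acts geometrically on a proper, finite-dimensional polyhedral complex with a unique convex bicombing, which is consistent, reversible and \(G\)-equivariant. This holds in particular if \(G\) is systolic or weakly systolic, a finitely presented \(C(6)\) group, or an Artin group of large type.
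\end{Cor}

The space \(Y\) is in general not uniquely geodesic, and we make no claim about \(\CAT(0)\) metrics. Nevertheless, the theory of convex bicombings now applies to these groups without modification. For instance, suppose that a group acts geometrically on a proper finite-dimensional space with an equivariant consistent convex bicombing. Then it satisfies the Farrell--Jones conjecture, by Kasprowski and R\"uping \cite{KR}, and it has an \(E\mathcal{Z}\)-structure, by Danielski \cite{Danielski}. Both conclusions thus hold for all groups in Corollary~\ref{cor:groups}. For systolic groups the second one goes back to \cite{OP}.

\subsection{Convex cores in injective hulls}

Basso \cite[Theorem~1.1]{Basso} showed that the complete metric spaces with a conical bicombing are, up to isometry, the complete subsets of injective metric spaces that are convex for some conical bicombing. This tells us where to look for \(Y\). Isbell's \textit{injective hull} \cite{Isbell} of a metric space \(X\) is the set
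\[
E(X)\coloneqq\Bigl\{f\colon X\to\R : f(x)=\sup_{w\in X}\bigl[d(x,w)-f(w)\bigr]\text{ for all }x\in X\Bigr\}
\]
with the supremum metric. It contains \(X\) isometrically via \(x\mapsto d_x\coloneqq d(x,\cdot)\).

For hyperbolic groups and Helly groups the whole hull serves as \(Y\). For systolic groups it is too large. Indeed, Hoda \cite{Hoda} proved that the \((3,3,3)\) triangle group has no geometric action on any injective space. We therefore cut the hull down. For vertices \(a\), \(b\), \(c\) of a graph \(X\) we put
\[
F(a,b,c)\coloneqq\min_{x\in X}\bigl[d(x,a)+d(x,b)+d(x,c)\bigr],
\]
and we define the \textit{defect} of \(f\in E(X)\) by
\begin{equation}\label{eq:theta}
\theta(f)\coloneqq\sup_{a,b,c\in X}\bigl[F(a,b,c)-f(a)-f(b)-f(c)\bigr].
\end{equation}
The space of Theorem~\ref{thm:main} is \(Y=\{f\in E(X):\theta(f)\leq 9\}\). For example, the \(1\)-skeleton of the equilateral tiling of the plane is isometric to \(\{p\in\Z^3: p_1+p_2+p_3=0\}\subset\ell_\infty^3\). Its injective hull is \(\ell_\infty^3\), the defect is \(\abs{p_1+p_2+p_3}\), and \(Y\) is a slab around the plane.

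In general it is not evident that \(Y\) is convex. Along a geodesic of a convex bicombing on \(E(X)\), each expression in brackets in \eqref{eq:theta} is a \textit{concave} function. We will show that their supremum is nevertheless convex wherever it is large. The reason is the following intersection property of the closed balls \(B(a,r)\).

\begin{Def}\label{def:three}
Let \(k\geq0\) be an integer. A graph has the \textit{three-ball property with margin} \(k\) if a family of balls \(B(a_i,r_i)\) with integer radii has a common vertex whenever
\begin{align}
r_i+r_j&\geq d(a_i,a_j)+2k, \label{eq:pairs}\\
r_i+r_j+r_l&\geq F(a_i,a_j,a_l) \label{eq:triples}
\end{align}
for all indices \(i\), \(j\), \(l\).
\end{Def}

Condition \eqref{eq:triples} is necessary for the existence of a common vertex. Notice also that \eqref{eq:pairs} gives \(r_i\geq k\). Since \(F(a,a,b)=d(a,b)\), it thus suffices to check \eqref{eq:triples} for distinct indices. Helly graphs have the three-ball property with margin \(0\).

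We write \(I(a,b)\) for the set of vertices on shortest paths from \(a\) to \(b\). Following \cite{Lang}, a graph has \textit{stable intervals} if the Hausdorff distance between \(I(a,b)\) and \(I(a,b')\) is uniformly bounded over all vertices \(a\) and all adjacent vertices \(b\), \(b'\). Theorem~\ref{thm:main} is a consequence of the next two results.

\begin{Thm}\label{thm:core}
Let \(X\) be a locally finite graph which has stable intervals and the three-ball property with margin \(k\). Then
\[
Y\coloneqq\{f\in E(X):\theta(f)\leq 3k+6\}
\]
is a proper metric space containing \(X\). It has properties \textup{(1)--(3)} of Theorem~\ref{thm:main}, with \(k+3\) in place of \(4\).
\end{Thm}

\begin{Thm}\label{thm:helly}
Every locally finite graph with convex balls has stable intervals and the three-ball property with margin \(1\).
\end{Thm}

The substance of Theorem~\ref{thm:helly} is the three-ball property. Earlier Helly theorems for these graphs are of a different kind. Bandelt and Chepoi \cite{BC} for weakly modular graphs, and Chalopin, Chepoi and Giocanti \cite{CCG} for graphs with convex balls, express the Helly number of convex sets in terms of local data. This number can be arbitrarily large, even for balls (see Example~\ref{ex:sun}). \'Swi\k{e}cicki \cite{Swiecicki} showed that if every three of four convex subcomplexes of a systolic complex intersect, then some simplex meets all four. Our argument needs an exact common vertex for arbitrarily many balls, and the margin provides it.

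Section~\ref{sec:hull} collects the results on injective hulls that we use. Theorem~\ref{thm:helly} is proved in Section~\ref{sec:balls} and Theorem~\ref{thm:core} in Section~\ref{sec:core}. These two sections are independent of each other.

\section{Injective hulls and straight geodesics}\label{sec:hull}

\subsection{The hull of a graph with stable intervals}

Let \(X\) be a graph. The space \(E(X)\) is injective, and for all \(f\in E(X)\) and \(x\), \(w\in X\) we have
\begin{equation}\label{eq:basic}
f(x)+f(w)\geq d(x,w)\qquad\text{and}\qquad d(f,d_x)=f(x);
\end{equation}
see \cite[Section~3]{Lang}. An automorphism \(\alpha\) of \(X\) acts isometrically on \(E(X)\) by \(f\mapsto f\circ\alpha^{-1}\). We need Lang's structure theorem, together with his description of the cells.

\begin{Thm}[{\cite[Theorem~1.1 and Section~4]{Lang}}]\label{thm:lang}
Let \(X\) be a locally finite graph with stable intervals. Then \(E(X)\) is proper and is a locally finite polyhedral complex, whose cells are permuted by \(\Aut(X)\). For every \(n\)-cell \(P\) there are \(x_1,\dots,x_n\in X\) such that:
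\begin{enumerate}
\item the map \(f\mapsto(f(x_1),\dots,f(x_n))\) is an isometry from \(P\) onto a polytope in \(\ell_\infty^n\);
\item for each \(w\in X\), the function \(f\mapsto f(w)\) on \(P\) is either a constant in \(\frac12\Z\), or has the form \(f\mapsto\pm f(x_i)+m\) with \(m\in\Z\).
\end{enumerate}
\end{Thm}

Here a cell consists of those \(f\) for which \(f(x)+f(w)=d(x,w)\) on the edges of a certain auxiliary graph with vertex set \(X\). The \(x_i\) represent the bipartite components of that graph, and (2) is obtained by taking alternating sums along its paths. In particular,
\begin{equation}\label{eq:finite}
\text{every }f\in E(X)\text{ takes only finitely many values modulo }\Z.
\end{equation}

For \(f\in E(X)\) and \(x\in X\) we call the elements of
\[
N_f(x)\coloneqq\{w\in X: f(x)+f(w)=d(x,w)\}
\]
the \textit{partners} of \(x\). They determine how the value at \(x\) changes near \(f\).

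\begin{Lem}\label{lem:variation}
Let \(X\) be as in Theorem~\ref{thm:lang} and let \(f\in E(X)\). There is \(\varepsilon>0\) such that
\[
g(x)-f(x)=\sup_{w\in N_f(x)}\bigl[f(w)-g(w)\bigr]
\]
for all \(x\in X\) and all \(g\in E(X)\) with \(d(f,g)\leq\varepsilon\).
\end{Lem}

\begin{proof}
By \eqref{eq:basic} and \eqref{eq:finite}, there is \(\varepsilon>0\) such that each of the numbers \(f(x)+f(w)-d(x,w)\) is either zero or at least \(2\varepsilon\). Since \(f\in E(X)\), it follows that \(N_f(x)\neq\varnothing\) for every \(x\). Suppose that \(d(f,g)\leq\varepsilon\). For \(w\in N_f(x)\) we have
\[
d(x,w)-g(w)=f(x)+f(w)-g(w)\geq f(x)-\varepsilon,
\]
whereas \(d(x,w)-g(w)\leq f(x)-\varepsilon\) for all other \(w\). Hence the supremum \(g(x)=\sup_w[d(x,w)-g(w)]\) may be taken over \(N_f(x)\), and the formula follows.
\end{proof}

\subsection{Straight geodesics}

A constant speed geodesic \(\gamma\colon[0,1]\to Z\) in a metric space is \textit{straight} if \(t\mapsto d(\gamma(t),z)\) is convex for every \(z\in Z\). All geodesics of a convex bicombing are straight. If \(\gamma\) is straight in \(E(X)\), then by \eqref{eq:basic},
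\begin{equation}\label{eq:straight}
t\mapsto\gamma(t)(w)\quad\text{is convex for every }w\in X.
\end{equation}
The \textit{combinatorial dimension} of a metric space is the supremum of the dimensions of the injective hulls of its finite subsets.

\begin{Thm}[{\cite[Theorems~1.1 and 1.2]{DL}}]\label{thm:DL}
A proper metric space with a conical bicombing has a convex bicombing. If every bounded subset of a metric space has finite combinatorial dimension, then the space has at most one convex bicombing, and such a bicombing is consistent and reversible.
\end{Thm}

This yields the following criterion.

\begin{Lem}\label{lem:criterion}
Let \(X\) be as in Theorem~\ref{thm:lang}. Suppose that \(Y\subset E(X)\) contains every straight geodesic of \(E(X)\) whose endpoints lie in \(Y\). Then \(Y\) has exactly one convex bicombing, and it is consistent, reversible and equivariant under all isometries of \(Y\).
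\end{Lem}

\begin{proof}
Injective spaces have conical bicombings \cite[Proposition~3.8]{Lang}. As \(E(X)\) is proper, it has a convex bicombing by Theorem~\ref{thm:DL}, and by assumption this bicombing restricts to \(Y\).

A bounded subset of \(Y\) lies in a closed ball \(B\) of \(E(X)\). The ball \(B\) is injective, so it contains an isometric copy of the injective hull of each of its finite subsets. It is also compact and hence meets only finitely many cells. Thus \(B\) has finite combinatorial dimension, and the second part of Theorem~\ref{thm:DL} applies to \(Y\). Equivariance follows from uniqueness, since isometries carry convex bicombings to convex bicombings.
\end{proof}

\section{Intersections of convex balls}\label{sec:balls}

Throughout this section, \(X\) is a locally finite graph with convex balls. We will often use the following immediate consequence of convexity:
\begin{equation}\label{eq:convex}
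\begin{gathered}
\text{if two vertices of a ball have a common neighbor}\\
\text{outside that ball, then they are equal or adjacent.}
\end{gathered}
\end{equation}

\subsection{Metric triangles}

Vertices \(u\), \(v\), \(w\) form a \textit{metric triangle} if any two of the intervals \(I(u,v)\), \(I(v,w)\), \(I(w,u)\) meet only in their common endpoint. The case \(u=v=w\) is allowed. A \textit{quasi-median} of \((x,y,z)\) is a metric triangle \((x',y',z')\) such that
\[
d(x,y)=d(x,x')+d(x',y')+d(y',y),
\]
and likewise for the pairs \((y,z)\) and \((x,z)\). Every triple has a quasi-median. To find one, choose successively \(x'\in I(x,y)\cap I(x,z)\), \(y'\in I(y,x')\cap I(y,z)\) and \(z'\in I(z,x')\cap I(z,y')\) as far as possible from \(x\), \(y\) and \(z\), respectively. The only structural result on graphs with convex balls that we need is the following.

\begin{Thm}[Chalopin, Chepoi and Giocanti \cite{CCG}]\label{thm:triangles}
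In a graph with convex balls, every metric triangle is equilateral or has side lengths \(1\), \(2\), \(2\).
\end{Thm}

We abbreviate \(e(x;a,b)\coloneqq d(x,a)+d(x,b)-d(a,b)\). If \((x',a',b')\) is a quasi-median of \((x,a,b)\), then
\begin{equation}\label{eq:excess}
e(x;a,b)=2d(x,x')+d(x',a')+d(x',b')-d(a',b').
\end{equation}

\begin{Lem}\label{lem:stable}
The graph \(X\) has stable intervals.
\end{Lem}

\begin{proof}
Let \((x',a',b')\) be a quasi-median of a triple \((x,a,b)\). By Theorem~\ref{thm:triangles}, we have \(d(a',b')\leq\max\{d(x',a'),d(x',b')\}\). Since \(a'\), \(b'\in I(a,b)\), it follows from \eqref{eq:excess} that
\[
d(x,I(a,b))\leq d(x,x')+\min\{d(x',a'),d(x',b')\}\leq e(x;a,b).
\]
If \(c\) is adjacent to \(b\) and \(x\in I(a,c)\), then \(e(x;a,b)\leq2\). By symmetry, \(I(a,b)\) and \(I(a,c)\) are at Hausdorff distance at most \(2\).
\end{proof}

\begin{Lem}\label{lem:descent}
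If \(e(x;a,b)\geq2\), then \(x\) has a neighbor \(y\) with \(d(y,a)=d(x,a)-1\) and \(d(y,b)\leq d(x,b)\).
\end{Lem}

\begin{proof}
Let \((x',a',b')\) be a quasi-median of \((x,a,b)\). If \(x'\neq x\), then any neighbor of \(x\) in \(I(x,x')\) is closer to both \(a\) and \(b\).

Suppose that \(x'=x\). Then \(a'\neq x\) by \eqref{eq:excess}. If \(d(a',b')>d(x,b')\), then Theorem~\ref{thm:triangles} forces \(d(x,b')=1\) and \(d(x,a')=d(a',b')=2\), so that \(e(x;a,b)=1\). This is excluded, and therefore \(d(a',b')\leq d(x,b')\). It follows that the ball \(B(b,d(x,b))\) contains \(a'\) as well as \(x\). By convexity it contains \(I(x,a')\), and we take for \(y\) a neighbor of \(x\) in this interval.
\end{proof}

\subsection{Three balls}

We first treat the smallest case of the three-ball property.

\begin{Lem}\label{lem:three}
Three balls \(B(a_i,r_i)\), \(i=1,2,3\), which satisfy \eqref{eq:pairs} with \(k=1\) and \eqref{eq:triples} have a common vertex.
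\end{Lem}

\begin{proof}
Put \(\delta_i\coloneqq d(\cdot,a_i)-r_i\). By \eqref{eq:triples} there are vertices at which \(\delta_1+\delta_2+\delta_3\leq0\). Among them choose \(x\) minimizing \(\sum_i\max\{\delta_i,0\}\). We may suppose that \(\delta_1(x)\geq\delta_2(x)\geq\delta_3(x)\) and \(\delta_1(x)>0\). Then \(\delta_3(x)<0\).

If \(\delta_1(x)+\delta_2(x)\leq0\), then walking \(\delta_1(x)\) steps from \(x\) towards \(a_1\) leads to a common vertex. Otherwise \(e(x;a_1,a_2)\geq2\) by \eqref{eq:pairs}. Lemma~\ref{lem:descent} then gives a neighbor \(y\) of \(x\) with
\[
\delta_1(y)=\delta_1(x)-1,\qquad\delta_2(y)\leq\delta_2(x),\qquad\delta_3(y)\leq\delta_3(x)+1\leq0.
\]
This contradicts the choice of \(x\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:helly}}

To pass from three balls to many, we look at the first steps of the geodesics from a vertex towards the center of one ball. The other balls turn out to cut out a chain of subsets of these steps.

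\begin{proof}[Proof of Theorem~\ref{thm:helly}]
By Lemma~\ref{lem:stable}, only the three-ball property remains to be shown. Since balls are finite, it suffices to consider finitely many balls \(B_i=B(a_i,r_i)\), \(i=1,\dots,n\), satisfying \eqref{eq:pairs} with \(k=1\) and \eqref{eq:triples}. We use induction on \(n\). The case \(n\leq3\) is covered by Lemma~\ref{lem:three}, so let \(n\geq4\).

Write \(a\coloneqq a_1\). For every \(j\geq2\) we have:
\begin{equation}\label{eq:step}
\text{each }u\in B_j\text{ with }d(u,a)\geq r_1\text{ has a neighbor in }B_j\text{ closer to }a.
\end{equation}
Indeed, \(u\neq a\) because \(r_1\geq1\). If \(d(u,a_j)<r_j\), then any neighbor closer to \(a\) will do. If \(d(u,a_j)=r_j\), then \(e(u;a,a_j)\geq2\) by \eqref{eq:pairs}, and Lemma~\ref{lem:descent} applies.

By induction, \(B_2\cap\dots\cap B_n\) is nonempty. Let \(x\) be a vertex of this set nearest to \(a\), and put \(m\coloneqq d(x,a)\). Suppose, for a contradiction, that \(m>r_1\). Then \(m\geq2\), and we consider the first two layers of \(I(x,a)\),
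\[
P\coloneqq B(x,1)\cap B(a,m-1),\qquad Q\coloneqq B(x,2)\cap B(a,m-2).
\]
By \eqref{eq:convex}, the vertices of \(P\) are pairwise adjacent. For \(y\in Q\), let \(P_y\) be the set of neighbors of \(y\) in \(P\). It is nonempty. We call two sets \textit{nested} if one contains the other.

\smallskip
\textit{Step 1. If \(y\), \(y'\in Q\) are adjacent, or if \(P_y\cap P_{y'}\neq\varnothing\), then \(P_y\) and \(P_{y'}\) are nested.}

In the second case, \(y\) and \(y'\) are equal or adjacent by \eqref{eq:convex}, applied to \(B(a,m-2)\). So let them be adjacent, and suppose that there are \(u\in P_y\setminus P_{y'}\) and \(u'\in P_{y'}\setminus P_y\). Then \(u\) and \(y'\) are distinct non-adjacent vertices of \(B(y,1)\), and \(u'\) is a common neighbor outside this ball. This contradicts \eqref{eq:convex}.

\smallskip
\textit{Step 2. For every \(j\geq2\) there is \(y_j\in Q\) with \(P\cap B_j=P_{y_j}\).}

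If \(y\in Q\cap B_j\), then \(P_y\subset I(x,y)\subset B_j\). Conversely, let \(u\in P\cap B_j\). Since \(d(u,a)=m-1\geq r_1\), it follows from \eqref{eq:step} that \(u\) has a neighbor in \(Q\cap B_j\). Thus
\begin{equation}\label{eq:union}
P\cap B_j=\bigcup_{y\in Q\cap B_j}P_y,
\end{equation}
and this set is nonempty by \eqref{eq:step}, applied to \(x\).

Choose \(y_j\in Q\cap B_j\) such that \(P_{y_j}\) is maximal under inclusion among the sets in this union. Suppose that \(y\), \(y'\in Q\cap B_j\) are adjacent and \(P_y\subset P_{y_j}\). By Step~1, \(P_{y'}\) meets \(P_y\) and hence \(P_{y_j}\). By Step~1 again and by maximality, \(P_{y'}\subset P_{y_j}\). Now \(Q\cap B_j\) is an intersection of balls, so it is convex and spans a connected subgraph. Therefore \(P_y\subset P_{y_j}\) for all \(y\in Q\cap B_j\), and the claim follows from \eqref{eq:union}.

\smallskip
\textit{Step 3. For all \(j\), \(l\geq2\), the set \(P\cap B_j\cap B_l\) is nonempty.}

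By Lemma~\ref{lem:three} there is \(z\in B_1\cap B_j\cap B_l\). Notice that \(d(z,a)<m\) and \(I(x,z)\subset B_j\cap B_l\). Let \((x',z',a')\) be a quasi-median of \((x,z,a)\). If \(x'\neq x\), then a neighbor of \(x\) in \(I(x,x')\) belongs to \(P\cap B_j\cap B_l\).

Suppose that \(x'=x\). As \(d(z,a)<d(x,a)\), we have \(d(z',a')<d(x,a')\). By Theorem~\ref{thm:triangles}, \(d(z',a')=1\) and \(d(x,a')=2\). Hence \(a'\in Q\) and \(d(z',a)=m-1\). Moreover, \(z'\in B_j\cap B_l\).

We claim that \(z'\) has a neighbor in \(Q\cap B_j\). By \eqref{eq:step}, it has a neighbor \(y\in B_j\) with \(d(y,a)=m-2\). By \eqref{eq:convex}, \(y\) is equal or adjacent to \(a'\), so \(d(x,y)\) is \(2\) or \(3\). In the first case \(y\in Q\cap B_j\). In the second case \(a'\in I(x,y)\subset B_j\), so \(a'\in Q\cap B_j\). This proves the claim.

In the same way, \(z'\) has a neighbor in \(Q\cap B_l\). Call these two neighbors \(q\) and \(q'\). They are equal or adjacent by \eqref{eq:convex}. By Step~1, the nonempty sets \(P_q\subset B_j\) and \(P_{q'}\subset B_l\) are nested, and Step~3 follows.

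\smallskip
By Steps~2 and~3, the sets \(P_{y_2},\dots,P_{y_n}\) intersect pairwise. By Step~1 they form a chain. A vertex of the smallest one lies in \(B_2\cap\dots\cap B_n\) and has distance \(m-1\) from \(a\). This contradicts the choice of \(x\). Hence \(m\leq r_1\), and \(x\) lies in all \(n\) balls.
\end{proof}

The margin cannot be omitted, even for systolic complexes.

\begin{Ex}\label{ex:sun}
Let \(n\geq4\). Take a complete graph on \(u_1,\dots,u_n\) and add vertices \(v_1,\dots,v_n\), joining \(v_i\) to all \(u_j\) with \(j\neq i\). This graph is chordal, so it is the \(1\)-skeleton of a systolic complex. Any \(n-1\) of the balls \(B(v_i,1)\) have a common vertex, but the whole family has none.
\end{Ex}

\section{Convex cores}\label{sec:core}

In this section, \(X\) is a locally finite graph which has stable intervals and the three-ball property with margin \(k\).

\subsection{Critical triples}

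For \(f\in E(X)\) we abbreviate
\[
D_f(a,b,c)\coloneqq F(a,b,c)-f(a)-f(b)-f(c),
\]
so that \(\theta(f)=\sup D_f\). By the definition of \(F\), we have \(\theta(d_x)\leq0\) for all \(x\in X\). Since \(\abs{D_f-D_g}\leq3d(f,g)\), the defect is a finite, \(3\)-Lipschitz function on \(E(X)\). By \eqref{eq:finite}, \(D_f\) takes finitely many values modulo \(\Z\), so its supremum is attained. We call \((a,b,c)\) \textit{critical} for \(f\) if \(D_f(a,b,c)=\theta(f)\). The set of critical triples is invariant under permutations of the entries.

The next lemma is the key step. If the defect is large and two entries of a critical triple are fixed, then the possible third entries are exactly the partners of a single vertex.

\begin{Lem}\label{lem:partner}
Let \(f\in E(X)\) satisfy \(\theta(f)\geq3k+6\), and let \((a,b,c)\) be critical for \(f\). Then there is \(x\in X\) such that
\[
N_f(x)=\{w\in X:(w,b,c)\text{ is critical for }f\}.
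\]
\end{Lem}

\begin{proof}
Denote the set on the right by \(W\), and write \(\theta\coloneqq\theta(f)\). We put
\[
s\coloneqq\lceil f(b)\rceil+k,\qquad t\coloneqq\lceil f(c)\rceil+k,\qquad\lambda\coloneqq\theta-(s-f(b))-(t-f(c)).
\]
Then \(\lambda>\theta-2k-2\). For every \(w\in X\),
\begin{equation}\label{eq:forced}
F(w,b,c)-s-t\leq f(w)+\lambda,\quad\text{with equality if and only if }w\in W.
\end{equation}
For \(w\in W\), let \(\rho(w)\coloneqq f(w)+\lambda\), which is an integer by \eqref{eq:forced}. For \(w\notin W\), let \(\rho(w)\) be the largest integer strictly smaller than \(f(w)+\lambda\). The left-hand side of \eqref{eq:forced} is an integer, so in both cases
\begin{equation}\label{eq:special}
\rho(w)+s+t\geq F(w,b,c).
\end{equation}

Consider the family consisting of the two \textit{special} balls \(B(b,s)\) and \(B(c,t)\), together with the balls \(B(w,\rho(w))\) for all \(w\in X\). By the \textit{surplus} of a ball we mean its radius minus the value of \(f\) at its center. The special balls have surplus at least \(k\). All others have surplus at least
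\[
\lambda-1>\theta-2k-3\geq k.
\]
Hence \eqref{eq:pairs} follows from \eqref{eq:basic}.

Next we check \eqref{eq:triples} for three distinct members of the family. If two of them are special, this is \eqref{eq:special}. Otherwise their total surplus is at least
\[
2(\theta-2k-3)+k=2\theta-(3k+6)\geq\theta,
\]
and \eqref{eq:triples} holds because \(D_f\leq\theta\).

By the three-ball property, the family has a common vertex \(x\). For \(w\in W\),
\[
\rho(w)\geq d(x,w)\geq F(w,b,c)-d(x,b)-d(x,c)\geq F(w,b,c)-s-t=\rho(w),
\]
and so \(d(x,w)-f(w)=\lambda\). For \(w\notin W\) we have \(d(x,w)-f(w)<\lambda\). Since \(a\in W\) and \(f\in E(X)\), it follows that \(f(x)=\lambda\) and \(N_f(x)=W\).
\end{proof}

\subsection{Convexity of the defect}

Lemmas~\ref{lem:variation} and~\ref{lem:partner} show that the supremum over one entry of a critical triple behaves locally like the distance to a vertex. This gives convexity in each of the three entries separately. To obtain joint convexity, we let the entries pass through their breakpoints one at a time. A passage from separate to joint convexity, for two variables and by a different argument, also underlies the uniqueness theorem for straight geodesics in \cite[Section~4]{DL}.

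\begin{Prop}\label{prop:convex}
Let \(f\in E(X)\) satisfy \(\theta(f)\geq3k+6\). Then there is \(\varepsilon>0\) with the following property. If \(g\), \(h\in E(X)\) are at distance at most \(\varepsilon\) from \(f\), and \(2f\leq g+h\) pointwise on \(X\), then
\[
2\theta(f)\leq\theta(g)+\theta(h).
\]
\end{Prop}

\begin{proof}
Let \(\varepsilon\) be given by Lemma~\ref{lem:variation}. For \(w\in X\) we define \(\phi_w\colon\R\to\R\) by
\[
\phi_w(t)\coloneqq\begin{cases}
t\,(f(w)-g(w)) & \text{if }t\geq0,\\
\abs{t}\,(f(w)-h(w)) & \text{if }t\leq0.
\end{cases}
\]
These functions are \(\varepsilon\)-Lipschitz and vanish at \(0\). By Lemma~\ref{lem:variation}, for every \(x\in X\),
\begin{equation}\label{eq:envelope}
\sup_{w\in N_f(x)}\phi_w(t)=\begin{cases}
t\,(g(x)-f(x)) & \text{if }t\geq0,\\
\abs{t}\,(h(x)-f(x)) & \text{if }t\leq0.
\end{cases}
\end{equation}
This is a convex function of \(t\), because \(g(x)+h(x)-2f(x)\geq0\).

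Let \(T\) be the set of critical triples for \(f\). For \(\eta\geq0\) we put
\[
\psi_\eta(t)\coloneqq\sup_{(a,b,c)\in T}\bigl[\phi_a(t-\eta)+\phi_b(t)+\phi_c(t+\eta)\bigr].
\]
We claim that \(\psi_\eta\) is convex if \(\eta>0\). It suffices to prove this near a given \(t_0\in\R\). At least two of the numbers \(t_0-\eta\), \(t_0\), \(t_0+\eta\) are nonzero. Suppose that the last two are; the other cases are treated in the same way, since \(T\) is symmetric. Then there is an open interval \(J\ni t_0\) on which all the functions \(t\mapsto\phi_b(t)+\phi_c(t+\eta)\) are affine. For every pair \((b,c)\) that extends to a critical triple, Lemma~\ref{lem:partner} provides a vertex \(x_{bc}\) whose partners are the vertices \(a\) with \((a,b,c)\in T\). Taking the outer supremum over all such pairs, we get
\[
\psi_\eta(t)=\sup_{(b,c)}\Bigl[\,\sup_{a\in N_f(x_{bc})}\phi_a(t-\eta)+\phi_b(t)+\phi_c(t+\eta)\Bigr].
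\]
By \eqref{eq:envelope}, this is a supremum of convex functions on \(J\). The claim follows.

Since \(\abs{\psi_\eta-\psi_0}\leq2\varepsilon\eta\), the function \(\psi_0\) is convex as well. We have \(\psi_0(0)=0\) and
\[
\psi_0(1)=\sup_T\,(D_g-D_f)\leq\theta(g)-\theta(f),\qquad
\psi_0(-1)=\sup_T\,(D_h-D_f)\leq\theta(h)-\theta(f).
\]
Hence \(0\leq\psi_0(1)+\psi_0(-1)\leq\theta(g)+\theta(h)-2\theta(f)\).
\end{proof}

\subsection{Proofs of the main results}

It remains to assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
The defect is continuous, \(\Aut(X)\)-invariant and non-positive on \(X\). Thus \(Y\) is a closed invariant subset of \(E(X)\) which contains \(X\). It is proper by Theorem~\ref{thm:lang}.

To prove (1), let \(f\in Y\) and consider the balls \(B(w,\lceil f(w)\rceil+k+2)\), \(w\in X\). They satisfy \eqref{eq:pairs} by \eqref{eq:basic}, and they satisfy \eqref{eq:triples} because \(\theta(f)\leq3(k+2)\). If \(x\) is a common vertex, then
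\[
d(f,d_x)=f(x)=\sup_{w\in X}\bigl[d(x,w)-f(w)\bigr]\leq k+3.
\]

To prove (2), let \(P\) be a cell of \(E(X)\), with the coordinates of Theorem~\ref{thm:lang}. Each function \(f\mapsto D_f(a,b,c)\) is affine on \(P\), and only finitely many linear parts occur. Therefore \(\theta\) is the maximum of finitely many affine functions on \(P\), and \(Y\cap P\) is a polytope or empty. If \(P'\) is a face of \(P\), then \(Y\cap P'\) is a possibly empty face of \(Y\cap P\). Hence the polytopes \(Y\cap P\) and their faces form a locally finite polyhedral complex, and \(\Aut(X)\) permutes them.

For (3) we use Lemma~\ref{lem:criterion}. Let \(\gamma\colon[0,1]\to E(X)\) be a straight geodesic with endpoints in \(Y\), and suppose that \(M\coloneqq\max\theta\circ\gamma>3k+6\). Let \(t\) be the smallest parameter at which the maximum is attained. Then \(t\in(0,1)\). By \eqref{eq:straight}, for small \(s>0\) we have \(2\gamma(t)\leq\gamma(t-s)+\gamma(t+s)\) pointwise on \(X\). For sufficiently small \(s\), Proposition~\ref{prop:convex} gives
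\[
2M\leq\theta(\gamma(t-s))+\theta(\gamma(t+s))<2M,
\]
a contradiction. So \(\gamma\) is contained in \(Y\), and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:helly}, we may apply Theorem~\ref{thm:core} with \(k=1\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Let \(G\) act geometrically on a graph \(X\) with convex balls. There are finitely many orbits of edges and the vertex stabilizers are finite, so \(X\) is locally finite. Let \(Y\) be given by Theorem~\ref{thm:main}. Since \(Y\) is proper and every point of \(Y\) is within distance \(4\) of the isometrically embedded set \(X\), the action of \(G\) on \(Y\) is proper and cocompact. A compact set meets only finitely many cells. Thus there are finitely many orbits of cells, and \(Y\) is finite-dimensional. The assertions about the bicombing are contained in Theorem~\ref{thm:main}(3).

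Finally, systolic and weakly systolic groups act geometrically on graphs with convex balls \cite{CCG}. Finitely presented \(C(6)\) groups are systolic by \cite{Wise} and \cite{OPrytula}, and Artin groups of large type are systolic by \cite{HO}.
\end{proof}

\end{document}
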